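\documentclass[a4paper,12pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\cC}{\mathcal C}
\newcommand{\dD}{\mathcal D}
\newcommand{\nN}{\mathcal N}
\newcommand{\qq}{\mathfrak q}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\dist}{\operatorname{dist}}

\title{Polynuclear growth and Tracy--Widom fluctuations for the driven $1$D stochastic Allen--Cahn equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
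We consider the $1$D Allen--Cahn equation with a tilted periodic potential and space-time white noise at a small temperature $\eps$. The main example is the driven overdamped sine-Gordon equation. On exponentially large scales, interfaces are created in pairs, travel, and annihilate. We prove that the solution converges on these scales to the polynuclear growth model, as predicted in the physics literature around 1980. The error is exponentially small, and the approximation holds for macroscopic times up to $e^{\delta/\eps}$. Consequently, at all large times in this window the solution has fluctuations of order $t^{1/3}$, with Tracy--Widom and Airy statistics.

The proof treats the equation as a reaction-diffusion equation in a random metastable background. A very small Cameron--Martin shift absorbs all restart errors, and a logarithmic translation argument shows that a nearly critical droplet cannot stay undecided.
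\end{abstract}

\tableofcontents

\section{Introduction}

This article is about the behaviour on exponentially large scales of the equation
\begin{equation}\label{e:main}
\partial_t u_\eps=\Delta u_\eps+f(u_\eps)+\sqrt{2\eps}\,\dot W,\qquad (t,x)\in\RR_+\times\RR .
\end{equation}
Here $\dot W$ is a space-time white noise on the whole line, $\eps>0$ is small, and $f$ is as follows.

\begin{assumption}\label{as:f}
The function $f$ is smooth and $1$-periodic. Moreover:
\begin{enumerate}
\item its zeros in $[0,1)$ are $0$ and $b$, with $f'(0)<0<f'(b)$;
\item $\int_0^1f>0$.
\end{enumerate}
\end{assumption}

The driven sine-Gordon equation is the case $f(u)=F-\sin(2\pi u+\arcsin F)$ with $0<F<1$. Each integer is a stable state of the deterministic equation, and it invades the integer below it. The interface between the two is the travelling wave $m(x-ct)$, where
\[
m''+cm'+f(m)=0,\qquad m(-\infty)=1,\quad m(+\infty)=0,\quad c>0 .
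\]
Let $V(u)=-\int_0^uf$, and let $\theta$ be the zero of $V$ in $(b,1)$. Then $V>0$ on $(-\infty,\theta)\setminus\{0\}$. The \emph{critical nucleus} is the even solution of $U''+f(U)=0$ with $U(0)=\theta$ and $U(\pm\infty)=0$. Its energy is
\[
E=\int_\RR\Big(\tfrac12(U')^2+V(U)\Big)dx=2\int_0^\theta\sqrt{2V(u)}\,du .
\]

The motion of a single interface under small white noise is well understood. For odd bistable $f$ it is diffusive \cite{BDMP95,Fun95,BBDMP98}. Xu, Zhao and Zhou \cite{XZZ} derived this for every polynomially small noise by means of functional correctors. Without the symmetry there is a drift \cite{BB98}. These results concern polynomial scales, on which no new interface appears. Among the directions raised in \cite{XZZ} are non-odd nonlinearities, and intervals so long that the description by one interface breaks down. Both features are present in \eqref{e:main}.

B\"uttiker and Landauer \cite{BL79} proposed the following picture. Pairs of interfaces nucleate at a rate $J\approx e^{-E/\eps}$ per unit length and time. They move apart at speed $c$ and annihilate on contact, so that $u_\eps$ grows at speed $\sqrt{2cJ}$. The resulting gas of interfaces was studied in \cite{BBLT81}, and Krug and Spohn \cite{KS89} predicted Kardar--Parisi--Zhang (KPZ) fluctuations. To our knowledge, none of this had been derived rigorously from \eqref{e:main}.

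This gas is the \emph{polynuclear growth} (PNG) model. Take a Poisson process of intensity $2$ on $\RR_+\times\RR$, and write $(t,x)\preceq(t',x')$ if $|x'-x|\le t'-t$. For an upper semicontinuous $h_0:\RR\to\ZZ$, the PNG height is
\[
h(t,x)=\max\{h_0(y)+k:\ (0,y)\preceq p_1\preceq\dots\preceq p_k\preceq(t,x)\},
\]
where $y\in\RR$, $k\ge0$, and $p_1,\dots,p_k$ are distinct Poisson points. Our main result is the following.

\begin{thm}\label{thm:main}
There exist $\delta>0$ and positive numbers $c_\eps,J_\eps$, with
\[
c_\eps\to c,\qquad \eps\log J_\eps\to-E\qquad(\eps\to0),
\]
such that the following holds with $T_\eps=\sqrt{2/(c_\eps J_\eps)}$ and $N=e^{\delta/\eps}$.

Let $h_0:\RR\to\ZZ$ have at most $N$ jumps, all of size one and at mutual distances at least $1/N$. Let $u_\eps$ solve \eqref{e:main} with $u_\eps(0,x)=h_0(x/(c_\eps T_\eps))$. Then $u_\eps$ can be coupled with the PNG height $h$ started from $h_0$ so that, for every $\beta\in(0,\frac12)$ and $\eps<\eps_0(f,\beta)$,
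\begin{equation}\label{e:mainbound}
\PP\big(|u_\eps(T_\eps t,\,c_\eps T_\eps x)-h(t,x)|\ge\beta\big)\le e^{-\delta\beta^2/\eps}.
\end{equation}
This holds for all $t\in[1/N,N]$ and $|x|\le N$ such that $|x\pm t-y|\ge1/N$ for every jump $y$ of $h_0$.
\end{thm}

In particular, the rescaled solution converges to the PNG model. Since the time in \eqref{e:mainbound} may grow exponentially in $1/\eps$, the long-time asymptotics of that model carry over to \eqref{e:main}.

\begin{cor}\label{cor:TW}
Let $t_\eps\to\infty$ with $t_\eps\le e^{\delta/(5\eps)}$.
\begin{enumerate}
\item If $h_0=0$, then the process
\[
x\mapsto(2t_\eps)^{-1/3}\Big(u_\eps\big(T_\eps t_\eps,\ c_\eps T_\eps(2t_\eps)^{2/3}x\big)-2t_\eps\Big)
\]
converges to the Airy$_1$ process in finite-dimensional distributions. In particular, $2^{2/3}t_\eps^{-1/3}(u_\eps(T_\eps t_\eps,0)-2t_\eps)$ converges to the GOE Tracy--Widom law.
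\item If $h_0(x)=-\min\{\lfloor t_\eps^4|x|\rfloor,\lceil4t_\eps^2\rceil\}$, then $t_\eps^{-1/3}(u_\eps(T_\eps t_\eps,0)-2t_\eps)$ converges to the GUE Tracy--Widom law.
\end{enumerate}
\end{cor}

\begin{rmk}
In the original units, the speed of growth in the corollary is $2/T_\eps=\sqrt{2c_\eps J_\eps}$. This is the formula of \cite{BL79}. Its activation energy is $E/2$, half the energy of the nucleus.
\end{rmk}

\begin{rmk}
The tilt $\int_0^1f$ is fixed throughout. We do not treat the limit $t\to\infty$ at fixed $\eps$, which is a case of the strong KPZ universality conjecture. We also do not compute the prefactor of $J_\eps$. Both $c_\eps$ and $J_\eps$ are defined through the equation in a finite box. An expansion in powers of $\eps$ would not be precise enough for \eqref{e:mainbound}.
\end{rmk}

The main difficulty is that the noise is not uniformly small on the relevant scale. In a square of side $T_\eps\approx e^{E/2\eps}$, every fluctuation with action below $E$ occurs exponentially many times, and many of them hit interfaces. The solution is therefore far, in supremum norm, from any manifold of multi-interface profiles, and the methods of the works above do not apply. In addition, the speed of the interfaces and the rate of nucleation are both needed up to exponentially small relative errors. Section~\ref{sec:overview} explains how we deal with this. We first comment on related work.

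\medskip
\textbf{Metastability.} On a fixed interval, the transition time between wells is known to exponential order \cite{FJL82} and with its prefactor \cite{BG13,BD26}. On long intervals, the equilibrium measure of the symmetric double well is described in \cite{OWW14,BBD24}. The closest dynamical results that we know concern nucleation and growth in the Ising model \cite{DS97,CM13}. They identify the exponential order of the relaxation time. The idea of comparing with a dynamics confined to the metastable phase comes from that literature.

\medskip
\textbf{KPZ universality.} Weak universality theorems such as \cite{HQ18,HX19,AC24} start from growth laws that are invariant under all shifts of the height, and they arrive at the KPZ equation. Equation \eqref{e:main} is only invariant under integer shifts, and its growth is activated. It reaches the KPZ class through a different solvable model. The asymptotics of that model are due to \cite{BDJ99,BR01,PS00,BFS08}.

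\subsection*{Notations}

Solutions are mild solutions. The difference of two solutions with the same noise solves a parabolic equation without noise, so the comparison principle applies. All statements are made for sufficiently small $\eps$. The constants $C$, and those implicit in $\lesssim$, never depend on $\eps$. We set
\[
K=\sup|f'|,\qquad C_0=\lceil K\rceil+1,\qquad C_1=10(C_0+\lceil c\rceil).
\]
Section~\ref{sec:prelim} fixes small constants $r,\gamma,a>0$ that depend only on $f$, with $a\le E/20$. We use the scales
\[
\varsigma=e^{-1/\eps^2},\qquad \ell=\lceil\eps^{-3}\rceil,\qquad M=\lceil e^{a/\eps}\rceil,\qquad R=M^{7/2},\qquad L=M^4 .
\]
Note that $e^{-\gamma\ell}\ll\varsigma^3$, and that $\varsigma\ll e^{-C/\eps}$ for every $C$.

A \emph{cell} is a square $[n,n+1]\times[k,k+1]$ with $n\in\ZZ_{\ge0}$ and $k\in\ZZ$. A \emph{block} is a cell dilated by the factor $L$. We identify a set of cells with its union. Finally, $t_j=jL$ and $I_x=[x-C_1L,x+C_1L]$.

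\subsection*{Organization of the article}

Section~\ref{sec:conv} constructs the background field and states three theorems: on the background, on interfaces, and on nucleation. It then derives Theorem~\ref{thm:main} and Corollary~\ref{cor:TW} from them. Section~\ref{sec:det} contains the deterministic estimates, and Section~\ref{sec:proofs} proves the three theorems.

\section{Convergence}\label{sec:conv}

\subsection{Overview of the proof}\label{sec:overview}

We modify $f$ just below the height $\theta$ of the nucleus, so that nucleation becomes impossible. Let $\phi$ solve the modified equation with the same noise. This background contains all the harmless large fluctuations. The difference $u_\eps-\phi$ solves an equation without noise. Every integer solves that equation exactly, except at the rare points where $\phi$ nearly reaches $\theta$. By periodicity, these points are the same for all layers, and they will produce the Poisson process.

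To obtain independence, we repeatedly restart the solution from step functions. Each restart makes an error far smaller than $\varsigma$, but the dynamics could amplify it. We therefore add a forcing $\pm\varsigma$, in the spirit of sprinkling in percolation. The forcing gives strict inequalities that absorb these errors, and it hardly changes the law of the solution.

For nucleation we only need large deviation estimates, which lose a factor $e^{\kappa/\eps}$ with $\kappa$ arbitrarily small. The blocks are exponentially large, and the smallness of their boundary layers more than compensates for this loss.

\subsection{Construction of the background field}

Fix $\kappa\in(0,a/100]$. Choose $\eta\in(0,(\theta-b)/4)$ and $b_0>1$ such that
\[
2\int_0^{\theta-2\eta}\sqrt{2V}>E-\frac\kappa2,\qquad 2\int_{-b_0}^0\sqrt{2V}>4E .
\]
Choose a smooth function $\tilde f$ with the following properties:
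\begin{itemize}
\item $\tilde f=f$ on $[-b_0,\theta-\eta]$, and $\tilde f\le f$ on $[\theta-\eta,\infty)$;
\item $\tilde f(u)=-u$ for large $|u|$;
\item $\tilde V(u)=-\int_0^u\tilde f$ is positive for $u\ne0$.
\end{itemize}
This is possible because $V(\theta-\eta)>0$. Put $g=f-\tilde f$ and $E(y)=2|\int_0^y\sqrt{2\tilde V}|$.

For a finite set $S$ of cells, let $u^S$, $\phi^S$ and $X^S$ solve \eqref{e:main} from zero initial data, with noise $\one_S\dot W$, and with the nonlinearities $f(u)$, $\tilde f(u)$ and $-u$ respectively. We extend them by zero to negative times.

\begin{thm}\label{thm:back}
Let $\mathcal Q$ be a set of at most $e^{3E/\eps}$ cells, and let $\beta\in(0,r]$. There are a constant $C$ and an event $\Omega_\beta$, with $\PP(\Omega_\beta^c)\le e^{-3E/\eps}$, on which the following hold for all $S,S'\subset\mathcal Q$.
\begin{enumerate}
\item $|\phi^S|\le C$ everywhere. In each square of side $\ell$ we have $|\phi^S|\le\beta$, except during at most $C$ unit time intervals.
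\item If $\varrho\le\ell$, and $S,S'$ agree in $(t-\varrho,t)\times(x-\varrho,x+\varrho)$, then $|\phi^S-\phi^{S'}|(t,x)\le Ce^{-\gamma\varrho}$.
\end{enumerate}
Moreover, for fixed $y\ne0$ and $\kappa'>0$, uniformly in $S\subset\mathcal Q$ and in the cell $Q$,
\begin{equation}\label{e:LD}
\PP\big(\phi^S/y\ge1\text{ somewhere on }Q\big)\le e^{-(E(y)-\kappa')/\eps}+e^{-3E/\eps}.
\end{equation}
\end{thm}

In particular,
\begin{equation}\label{e:q}
\PP\big(\sup\nolimits_Q\phi^S\ge\theta-2\eta\big)\le\qq:=e^{-(E-\kappa)/\eps},\qquad \PP\big(\inf\nolimits_Q\phi^S\le-b_0\big)\le2e^{-3E/\eps}.
\end{equation}

Now let $\Lambda=[0,t_*]\times[-x_*,x_*]$ be a union of blocks with at most $e^{2E/\eps}$ cells, and write $\phi=\phi^\Lambda$. Fix a deterministic initial datum with oscillation at most $e^{E/\eps}$. Let $u^\pm$ solve \eqref{e:main} from this datum, with noise $\one_\Lambda\dot W$ and an additional forcing $\pm\varsigma\one_\Lambda$. In $\Lambda$, the functions $w^\pm=u^\pm-\phi$ satisfy $\Res w^\pm=\pm\varsigma$, where
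\[
\Res w=\partial_tw-\Delta w-F_\phi(w)-g(\phi),\qquad F_\phi(w)=f(\phi+w)-f(\phi).
\]
The function $F_\phi$ is $K$-Lipschitz and $1$-periodic, and it vanishes on $\ZZ$.

Let $\Omega^\Lambda$ be the event that $\Omega_r$ occurs for $\mathcal Q=\Lambda$ and that $\phi>-b_0$ in $\Lambda$. Its complement has probability $\lesssim e^{-E/\eps}$. On $\Omega^\Lambda$ we have $g(\phi)\ge0$ in $\Lambda$, and $w^\pm$ stays within $e^{3E/\eps}$ of its initial datum. The bound $1/\varsigma$ in the next lemma will therefore hold in all our applications.

\begin{lem}\label{lem:margin}
Let $t-s\ge1$ and $\varrho=C_0(t-s)+\ell$. Suppose that $\Pi=[s,t]\times[x-\varrho,x+\varrho]\subset\Lambda$, and that $|\psi-w^\pm|\le1/\varsigma$ on $\Pi$.
\begin{enumerate}
\item If $\Res\psi\ge-\varsigma/2$ in $\Pi$, and $w^-\le\psi$ on the base of $\Pi$, then $w^-(t,x)\le\psi(t,x)-\varsigma^2$.
\item If $\Res\psi\le\varsigma/2$ in $\Pi$, and $w^+\ge\psi$ on the base of $\Pi$, then $w^+(t,x)\ge\psi(t,x)+\varsigma^2$.
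\end{enumerate}
\end{lem}

\begin{proof}
Let $d=w^--\psi$ in the first case and $d=\psi-w^+$ in the second. Then $\partial_td\le\Delta d+K|d|-\varsigma/2$. The function
\[
(t',x')\mapsto-\frac{\varsigma}{2K}\big(1-e^{-K(t'-s)}\big)+\frac4\varsigma\,e^{C_0(t'-s)-\varrho}\cosh(x'-x)
\]
satisfies the reverse inequality and dominates $d$ on the parabolic boundary of $\Pi$. Its value at $(t,x)$ is below $-\varsigma^2$.
\end{proof}

We call the case of a constant $\psi=n\in\ZZ$ the \emph{crude rule}. On $\Omega^\Lambda$, its second part always applies, and its first part applies if $g(\phi)=0$ in $\Pi$. The next theorem improves the speed $C_0$ to the true speed.

\begin{thm}\label{thm:front}
There are numbers $c_\eps\to c$, which do not depend on $\Lambda$ or on the initial datum, with the following property. Outside an event of probability $\lesssim e^{-E/\eps}$, the following hold whenever $n\in\ZZ$, $1\le t-s\le L$ and $[s,t]\times I_x\subset\Lambda$.
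\begin{enumerate}
\item Suppose that $g(\phi)=0$ in $[s,t]\times I_x$ and that $w^-(s,\cdot)\le n$ on $I_x$. If $w^-(s,y)\le n-1$ for $|y-x|\le c_\eps(t-s)+2R$, then $w^-(t,x)\le n-1$.
\item Suppose that $w^+(s,\cdot)\ge n-1$ on $I_x$. If $w^+(s,\cdot)\ge n$ on $[y-2R,y+2R]$ for some $y$ with $|y-x|\le c_\eps(t-s)$, then $w^+(t,x)\ge n$.
\end{enumerate}
\end{thm}

We turn to nucleation. For a block $B$ with time interval $[s,s+L]$, set
\[
\nN_B=\Big\{\sup_xu^B(s+L,x)>\theta\Big\},\qquad J_\eps=L^{-2}\,\PP(\nN_B),\qquad w^B=u^B-\phi^B .
\]
The number $J_\eps$ depends neither on $B$ nor on $\kappa$. Let $\tau$ be the first time at which $\phi^B$ leaves $(-b_0,\theta-2\eta)$ at some point. We call $B$ \emph{hot} if $\tau\le s+L$. Since $w^B=0$ up to time $\tau$, the event $\nN_B$ implies that $B$ is hot. These events depend only on the noise in $B$.

Given constants $C_2$ and $C_3\ge C_2+1$, put $\tau'=\tau+C_2R$. The \emph{core} of $B$ is the set of its points at distance at least $C_3R$ from $\partial B$. We call a hot block \emph{regular} if the following hold.
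\begin{itemize}
\item[(R1)] Up to time $s+L$ we have $\phi^B>-b_0$. Up to that time we also have $\phi^B<\theta-2\eta$, except at points of the core with $t\le\tau+\ell+1$.
\item[(R2)] Up to time $\tau'$ we have $|w^B|\le\varsigma^3$, except at points of $B$ at distance at least $\ell$ from $\partial B$.
\item[(R3)] $w^B(\tau',\cdot)\le\one_{\nN_B}+\varsigma^3$. On $\nN_B$, moreover, $w^B(\tau',\cdot)\ge1-\varsigma^3$ on an interval of length $10R$ inside the block.
\end{itemize}

\begin{thm}\label{thm:nucl}
There are $C_2,C_3$, depending only on $f$, such that
\[
\PP(B\text{ is hot})\lesssim\qq L^2,\qquad \PP(B\text{ is hot and not regular})\lesssim\qq L^2M^{-1/2},\qquad J_\eps\ge e^{-(E+\kappa)/\eps}.
\]
\end{thm}

Since $\kappa$ is arbitrary, this gives $\eps\log J_\eps\to-E$.

\subsection{Convergence to the PNG model -- proof of Theorem~\ref{thm:main}}

We assume Theorems~\ref{thm:back}, \ref{thm:front} and \ref{thm:nucl}, and take $\kappa=\delta\le a/100$. We work in the original units. The Poisson intensity is then $J_\eps$, and the PNG steps have speed $c_\eps$. We keep the names $h_0$ and $h$, and write $(t,x)$ for the point at which \eqref{e:mainbound} is to be proved.

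Let $t_*$ be the smallest multiple of $L$ above $NT_\eps+2L$, and let $x_*=20C_1t_*$. Theorem~\ref{thm:nucl} gives
\[
|\Lambda|\le e^{2E/\eps},\qquad T_\eps\gg L^2,\qquad \qq|\Lambda|\lesssim N^4 .
\]

\medskip
\emph{Step 1: reduction.} Let $u^0$ be the solution with noise $\one_\Lambda\dot W$ and no additional forcing. Gr\"onwall's lemma with an exponential weight gives
\[
\|u_\eps(t,x)-u^0(t,x)\|_{L^2(\PP)}\lesssim e^{C_1t_*+|x|-x_*}\le\varsigma .
\]
By comparison, $u^-\le u^0\le u^+$. By the Cameron--Martin theorem, the law of $u^\pm$ is that of $u^0$ under a change of measure whose density $Z$ satisfies
\[
\EE(Z-1)^2=\exp\big(\varsigma^2|\Lambda|/(2\eps)\big)-1\le\varsigma .
\]
Since $u^0(t,x)$ has standard deviation at most $e^{C/\eps}$, the Cauchy--Schwarz inequality gives $\EE(u^+-u^-)(t,x)\le\varsigma^{1/3}$.

Also, \eqref{e:LD} gives $\PP(|\phi(t,x)|\ge\beta/2)\le e^{-2\delta\beta^2/\eps}$ if $\delta$ is small in terms of $f$. It therefore suffices to show that, outside an event of probability $1/N$,
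\begin{equation}\label{e:goal}
w^-(t,x)\le h(t,x)\le w^+(t,x).
\end{equation}

\medskip
\emph{Step 2: the good event.} The variables $\one_{\nN_B}$ are independent and have mean $J_\eps L^2$. We couple them with the Poisson process so that the number of points in $B$ equals $\one_{\nN_B}$, except with probability at most $(J_\eps L^2)^2$. We delete the Poisson points outside $\Lambda$, which does not change $h(t,x)$. Put
\[
\rho_j=10C_1L+2Rj,\qquad \rho=10\rho_{t_*/L}\lesssim t_*M^{-1/2}.
\]
The \emph{marked points} are the centres of the hot blocks in $\Lambda$, the points $(0,y)$ where $y$ is a jump of $h_0$, and $(t,x)$. We assume the following.
\begin{itemize}
\item[(a)] $\Omega^\Lambda$ occurs, and the conclusions of Theorem~\ref{thm:front} hold.
\item[(b)] All hot blocks in $\Lambda$ are regular, and $\phi<\theta-2\eta$ in $\Lambda$ outside the cores.
\item[(c)] Each block $B\subset\Lambda$ contains exactly $\one_{\nN_B}$ Poisson points.
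\item[(d)] Any two distinct marked points $(s,y)$ and $(s',y')$ satisfy $\big||y-y'|-c_\eps|s-s'|\big|\ge\rho$.
\end{itemize}
By Theorem~\ref{thm:nucl} and \eqref{e:q}, (b) fails with probability $\lesssim N^4M^{-1/2}$. Conditions (a) and (c) fail with probability $\lesssim e^{-E/4\eps}$.

For two deterministic marked points, (d) follows from the hypotheses of the theorem, because $\rho\ll T_\eps/N$. Given one marked point, there are $\lesssim\rho t_*/L^2$ blocks whose centres would violate (d). The expected number of marked points is $\lesssim N^4$, and distinct blocks are independent. So (d) fails with probability $\lesssim N^8M^{-1/2}$. The sum of all these probabilities is less than $1/N$.

We record two consequences of (b) and Theorem~\ref{thm:back}(2). First, within $\Lambda$, the function $g(\phi)$ vanishes except in the cores of hot blocks, at times in $[\tau,\tau+\ell+1]$. Second, for a hot block $B$ in the row $[t_j,t_{j+1}]$,
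\begin{equation}\label{e:resB}
|\Res w^B|\le\varsigma/2\quad\text{at the points of $\Lambda$ with time in $[t_j,\tau']$ that lie in no other hot block.}
\end{equation}
Indeed, $\Res w^B=F_{\phi^B}(w^B)-F_\phi(w^B)+g(\phi^B)-g(\phi)$. At points of $B$ at distance at least $\ell$ from $\partial B$, we have $|\phi-\phi^B|\lesssim e^{-\gamma\ell}$. At the other points both terms with $g$ vanish, and (R2) applies.

\medskip
\emph{Step 3: sources.} There are two kinds of sources $\alpha$, each with a base, a birth time $t_\alpha$ and a level $n_\alpha$.
\begin{itemize}
\item Each component of $\{h_0\ge n\}$, for $\min h_0\le n\le\max h_0$, is the base of a source with $t_\alpha=0$ and $n_\alpha=n$.
\item Each Poisson point $(t_\alpha,x_\alpha)$ is a source with base $\{x_\alpha\}$ and level $n_\alpha=h(t_\alpha,x_\alpha)$.
\end{itemize}
Let $\cC_\alpha(s,\varrho)$ be the base with both ends moved outwards by $c_\eps(s-t_\alpha)+\varrho$. Then
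\[
h(s,y)=\max\{n_\alpha:\ t_\alpha\le s,\ y\in\cC_\alpha(s,0)\}.
\]
The lowest source has base $\RR$. By (d), every other source $\alpha$ has a \emph{parent} $\alpha'$, born at time zero or in an earlier row, such that
\begin{equation}\label{e:parent}
n_{\alpha'}=n_\alpha-1,\qquad \cC_\alpha(s,\rho/2)\subset\cC_{\alpha'}(s,0)\quad\text{for }s\ge t_\alpha .
\end{equation}
The next two steps are inductions on $j$, in the shrinking intervals
\[
\dD_j=\{y:\ |y|\le C_1t_*+10C_1(t_*-t_j)\}.
\]

\medskip
\emph{Step 4: the upper bound.} Let $H_j(y)=\max\{n_\alpha:\ t_\alpha\le t_j,\ y\in\cC_\alpha(t_j,\rho_j)\}$. We claim that $w^-(t_j,\cdot)\le H_j$ on $\dD_j$. This is clear for $j=0$. Assume it for $j$, and let $y\in\dD_{j+1}$.

Suppose first that no hot block of row $j$ meets $I_y$. Put $n=H_{j+1}(y)+1$. Since $\rho_{j+1}=\rho_j+2R$, we have $H_j\le n-1$ within distance $c_\eps L+2R$ of $y$. By \eqref{e:parent}, $H_j\le H_j(y)+1\le n$ on $I_y$. Theorem~\ref{thm:front}(1) gives $w^-(t_{j+1},y)\le H_{j+1}(y)$.

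Suppose next that a hot block $B$ of row $j$ meets $I_y$. By (d), it is the only one, and $H_j$ equals a constant $n$ on $I_y$. By (d) again, the Poisson point in $B$, if there is one, has level $n+1$. We apply Lemma~\ref{lem:margin} on $[t_j,\tau']$ with $\psi=n+w^B$, using \eqref{e:resB}. Together with (R3), this gives $w^-(\tau',\cdot)\le n+\one_{\nN_B}$ within distance $C_0L+\ell$ of $y$. The crude rule then gives
\[
w^-(t_{j+1},y)\le n+\one_{\nN_B}\le H_{j+1}(y).
\]

\medskip
\emph{Step 5: the lower bound.} We claim that each source with $t_\alpha\le t_j$ has an interval $\Sigma_\alpha(j)$ with these properties:
\begin{itemize}
\item its length is at least $4R$;
\item its ends are within $\rho_j$ of the corresponding ends of $\cC_\alpha(t_j,0)$;
\item $w^+(t_j,\cdot)\ge n_\alpha$ on $\Sigma_\alpha(j)\cap\dD_j$.
\end{itemize}
For $j=0$ we take the bases. For the lowest source, the claim propagates by the crude rule.

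For any other source with $t_\alpha\le t_j$, let $\Sigma_\alpha(j+1)$ be $\Sigma_\alpha(j)$ with both ends moved outwards by $c_\eps L-2R$. If $y\in\Sigma_\alpha(j+1)\cap\dD_{j+1}$, then $I_y\subset\Sigma_{\alpha'}(j)\cap\dD_j$ by \eqref{e:parent}. Theorem~\ref{thm:front}(2) gives $w^+(t_{j+1},y)\ge n_\alpha$.

Finally, let $\alpha$ be born in a block $B$ of row $j$. If $B$ is at horizontal distance more than $2L$ from $\dD_{j+1}$, any interval of length $4R$ inside the block will do. Otherwise \eqref{e:parent} gives $w^+(t_j,\cdot)\ge n_\alpha-1$ within distance $3C_1L$ of $B$. By the crude rule, the same bound holds at time $\tau'$ within distance $2C_1L$ of $B$. By Lemma~\ref{lem:margin}, \eqref{e:resB} and (R3), we have $w^+(\tau',\cdot)\ge n_\alpha$ on an interval of length $10R$ inside the block. Theorem~\ref{thm:front}(2) on $[\tau',t_{j+1}]$ preserves this bound on the central part of length $6R$. We take that part as $\Sigma_\alpha(j+1)$.

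\medskip
\emph{Step 6: conclusion.} Choose $j$ with $1\le t-t_j\le L+1$. By (d), no hot block meets $[t_j,t]\times I_x$, and $H_j=h(t,x)$ on $I_x$. Also $I_x\subset\Sigma_\alpha(j)$ for a source $\alpha$ of level $h(t,x)$. The crude rule now gives \eqref{e:goal}. \qed

\begin{proof}[Proof of Corollary~\ref{cor:TW}]
We return to macroscopic units. By Theorem~\ref{thm:main}, it suffices to prove both statements for $h$. For $h_0=0$, the stated convergence of $h$ to the Airy$_1$ process is proved in \cite{BFS08}. Its one-point version is due to \cite{BR01,PS00}.

For the second statement, write $t=t_\eps$. With probability tending to one, there are at most $3t^2$ Poisson points preceding $(t,0)$. On this event only starting points with $|y|\le4t^{-2}$ matter. The part of the backward cone of $(t,0)$ that is reachable from such points but not from $(0,0)$ has area $O(1/t)$. So it is empty with probability tending to one. Then $h(t,0)$ is the length of the longest chain from $(0,0)$ to $(t,0)$. This is the longest increasing subsequence of a uniform permutation of Poisson$(t^2)$ size, and the limit is the theorem of \cite{BDJ99}.
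\end{proof}

\section{Analysis of the deterministic flow}\label{sec:det}

\subsection{Preliminaries}\label{sec:prelim}

We fix $\gamma\in(0,\frac14)$ and a small $r>0$ such that $10r<\min\{b,1-\theta\}$ and $f'\le-2\gamma$ on $[-10r,10r]$. Put $\lambda=\min\{f(-r),-f(r)\}>0$. For $r$ small enough, the following classical facts hold.

\begin{itemize}
\item[(F1)] Let $\partial_ty=\Delta y+f(y)$ and $\|y(0)-m(\cdot-z)\|_\infty=d\le r$. Then $\|y(t)-m(\cdot-z'-ct)\|_\infty\le Cde^{-t/C}$ for some $z'$ with $|z'-z|\le Cd$. The solution started from $\one_{x\le0}$ approaches a translate of the wave uniformly. See \cite[Theorem~3.1]{FM77} and \cite[Section~5.4]{Hen81}.
\item[(F2)] There are $D,c',t'>0$ with the following property. Let $v$ be bounded on bounded time intervals, with $\partial_tv\ge\Delta v+f(v)-\lambda$. Suppose that $v(0,\cdot)\ge-r$, and that $v(0,\cdot)\ge1-2r$ on $[-D,D]$. Then $v(t,\cdot)\ge1-2r$ on $[-c't,c't]$ for $t\ge t'$. This follows by comparison from \cite[Theorem~3.2]{FM77}, applied to the bistable function $f-f(-r)$ on $[-r,1-r]$.
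\end{itemize}

We also use two elementary estimates. The first is the finite speed of propagation. Suppose that $\partial_td\le\Delta d+K|d|$ and $d\le A$ in $[s,t]\times[x-\varrho,x+\varrho]$, and that $d\le0$ on the base. The barrier from Lemma~\ref{lem:margin} gives
\begin{equation}\label{e:speed}
d(t,x)\le2Ae^{C_0(t-s)-\varrho}.
\end{equation}

The second is continuity. If $u$ solves the equation with some forcing, and $Y$ solves $\partial_tY=\Delta Y-Y$ with the same forcing, then $v=u-Y$ satisfies
\begin{equation}\label{e:v}
\partial_tv=\Delta v+f(v+Y)+Y .
\end{equation}
Write $\|\cdot\|_z=\sup_xe^{-|x-z|}|\cdot|$. For two such pairs with $Y(0)=Y'(0)=0$, Gr\"onwall's lemma gives
\begin{equation}\label{e:cont}
\sup_{s\le t}\|(u-u')(s)\|_z\le C_t\Big(\|(u-u')(0)\|_z+\sup_{s\le t}\|(Y-Y')(s)\|_z\Big).
\end{equation}
The same holds for $\tilde f$, and in the unweighted norm.

We now fix the remaining constants. Let $r_1\in(0,r/2)$ satisfy $2Kr_1\le\lambda$, and let it be small enough for Lemma~\ref{lem:calm} below. We call a background $\phi$ \emph{calm} where $|\phi|\le r_1$. There,
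\begin{equation}\label{e:calm}
|F_\phi-f|\le2Kr_1\le\lambda,\qquad F_\phi'\le-2\gamma\ \text{ within distance $9r$ of $\ZZ$}.
\end{equation}
Choose $r_2\in(0,r_1/8)$ so small that $|Y|\le2r_2$ has two consequences in \eqref{e:v}. First, $|f(v+Y)+Y-f(v)|\le\lambda$. Second, the constants $\pm r_1/4$ are a supersolution and a subsolution. In particular,
\begin{equation}\label{e:quiet}
\sup|X^S|\le2r_2\quad\Longrightarrow\quad \phi^S=u^S\ \text{ and }\ |\phi^S|\le r_1/2 .
\end{equation}

For a cell $Q$ put $\zeta_Q=C_*\sup_pe^{\dist(p,Q)/4}|X^Q(p)|$, where $C_*=\sup_p\sum_Qe^{-\dist(p,Q)/4}$. Then
\begin{equation}\label{e:X}
|X^S(p)|\le C_*^{-1}\sum_{Q\in S}\zeta_Q\,e^{-\dist(p,Q)/4}\le\max_{Q\in S}\zeta_Q .
\end{equation}
The $\zeta_Q$ are independent and identically distributed, and $\zeta_Q/\sqrt\eps$ is a finite Gaussian seminorm whose law does not depend on $\eps$. By Fernique's theorem, $\PP(\zeta_Q>y)\le Ce^{-y^2/(C\eps)}$. We call $Q$ \emph{quiet} if $\zeta_Q\le r_2$. Fix $c_0>0$ such that this fails with probability at most $e^{-c_0/\eps}$, and set
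\[
a=\min\{c_0,E\}/20 .
\]
Thus any $O(L^2)$ given cells are all quiet, except with probability at most $M^{-1}$.

\subsection{Barriers}

\begin{lem}\label{lem:tube}
For $\beta,A>0$ there are $d_0,\beta'>0$ and $\sigma\in(0,1)$ with the following property. Let $x(\cdot)$ be $\sigma$-Lipschitz on $[0,t]$. Suppose that $|X^S|\le\beta'$ and $|\phi^S-X^S|\le A$ in the tube $\{(s,y):\ s\le t,\ |y-x(s)|\le d_0\}$. Then $|\phi^S(t,x(t))|\le\beta$.
\end{lem}

\begin{proof}
Choose $p_0\in(0,\beta/2)$ so small that $\tilde V'(p_0)>0$ and $\tilde V>\tilde V(p_0)$ on $(p_0,\infty)$. The even solution of $p''+\tilde f(p)=0$ with $p(0)=p_0$ increases to infinity with $|y|$. So it exceeds $A+1$ at $\pm d_0$ for some $d_0$. By continuous dependence, for small $\nu>0$ the even solution of $p''+\tilde f(p)=-\nu$ with $p(0)=p_0$ is positive on $[-d_0,d_0]$ and exceeds $A$ at both ends.

If $\sigma$ and $\beta'\le\beta/2$ are small in terms of $\nu$, then $p(y-x(s))$ is a supersolution of \eqref{e:v} in the tube, with $\tilde f$ in place of $f$ and $Y=X^S$. Hence $(\phi^S-X^S)(t,x(t))\le p_0$. The lower bound is obtained in the same way, since $\tilde V$ is also positive on the negative axis. To combine the two bounds, take the larger $d_0$ and the smaller $\sigma$ and $\beta'$.
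\end{proof}

\subsection{The cost of nucleation}

A \emph{control} is a forcing $G\in L^2(\RR_+\times\RR)$. Its \emph{cost} is $\frac14\|G\|_{L^2}^2$.

\begin{lem}\label{lem:energy}
Let $\partial_ty=\Delta y+\tilde f(y)+G$ with $y(0)=0$. If $y$ takes the value $z$ somewhere, then $G$ has cost at least $E(z)$.
\end{lem}

\begin{proof}
The energy $\mathcal H(y)=\int(\frac12y_x^2+\tilde V(y))$ satisfies
\[
\frac{d}{dt}\mathcal H(y)=-\|y_t\|_2^2+\langle G,y_t\rangle\le\tfrac14\|G(t)\|_2^2 .
\]
Also $\mathcal H(y)\ge\int\sqrt{2\tilde V(y)}\,|y_x|\ge E(z)$ for any $H^1$ function that takes the value $z$.
\end{proof}

The next lemma says that a solution which survives for a long time can be made supercritical at almost no cost. It requires no classification of such solutions. Its logarithmic profile is borrowed from the Mermin--Wagner argument \cite{Pfi81}.

\begin{lem}\label{lem:push}
For every $\kappa>0$ there are an integer $s_1$ and a constant $A$ with the following property. Let $\partial_ty=\Delta y+f(y)$, with $-r\le y(0)\le2$ and $y(s_1,0)\ge r/4$. Then there is a control $G\ge0$, supported in $[0,s_1]\times[-A,A]$ and of cost at most $\kappa$, such that the controlled solution $y_G$ with the same initial datum satisfies $y_G(s_1,\cdot)\ge1-r/2$ on an interval of length $2D$ in $[-A,A]$.
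\end{lem}

\begin{proof}
Let $\nu>0$ be small. There is an integer $s_2\lesssim\log(1/\nu)$ with two properties:
\begin{itemize}
\item the solution of $\dot z=f(z)$ started from $b-\nu$ is below $r/8$ at time $s_2$;
\item the solution of $\dot z=f(z)+3K\nu$ started from $b-2\nu$ is above $1-r/4$ at time $s_2$.
\end{itemize}
Put $D_1=D+C_0s_2+C$ with a large constant $C$. Let $s_3$ be a large integer, and set $s_1=s_3+s_2$.

By the first property and \eqref{e:speed}, the hypothesis $y(s_1,0)\ge r/4$ implies that $y(s_3,x_0)\ge b-\nu$ for some $|x_0|\le D_1$. We move $x_0$ to the origin.

We first spread this value over an interval. We have $-r\le y\le2$, and hence $|y_x|\le C'$ for $t\ge1$, with $C'$ depending only on $f$. For $1\le t\le s_3$ put
\[
\sigma(t)=\frac{D_1}{(1+s_3-t)\log s_3},\qquad \xi(t)=\int_1^t\sigma,\qquad G(t,x)=C'\sigma(t)\,\one_{|x|\le D_1+(K+2)(s_3-t)} .
\]
Then $\xi(s_3)=D_1$. The cost of this part of $G$ is $O(1/\log s_3)$ as $s_3\to\infty$ with $\nu$ fixed.

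For $|\omega|\le1$, the function $y(t,x-\omega\xi(t))$ is a subsolution of the equation forced by $C'\sigma(t)$ on the whole line. The heat kernel at time $s$ has mass at most $2e^{s-d}$ outside $[-d,d]$. By Duhamel's formula, the forcing outside the support of $G$ therefore contributes at most
\[
C'\sup\sigma\int_0^\infty e^{Ks}\,2e^{s-(K+2)s}\,ds=O(1/\log s_3)
\]
at the points $(s_3,x)$ with $|x|\le D_1$. Taking $\omega=x/D_1$, we get $y_G(s_3,\cdot)\ge b-2\nu$ on $[-D_1,D_1]$ for large $s_3$.

On $[s_3,s_1]$ we take $G=3K\nu\one_{|x|\le D_1}$, which costs $O(\nu^2\log^2\nu)$. The second property and \eqref{e:speed} give $y_G(s_1,\cdot)\ge1-r/2$ on $[-D,D]$. It remains to choose $\nu$ small and then $s_3$ large.
\end{proof}

\begin{lem}\label{lem:path}
For every $\kappa>0$ there are an integer $s_4$ and a control, supported in $[0,s_4]\times[-s_4,s_4]$ and of cost at most $E+\kappa/2$, with the following property. The controlled solution $y$ started from $0$ satisfies $y(s_4,\cdot)\ge-r/4$ everywhere, and $y(s_4,\cdot)\ge1-3r/4$ on an interval of length $2D$ in $[-s_4,s_4]$.
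\end{lem}

\begin{proof}
We use the time reversal of the gradient flow, as in \cite{FJL82}. Take $s_1$ from Lemma~\ref{lem:push} with $\kappa/4$ in place of $\kappa$. Let $\bar y$ be the uncontrolled solution started from $\bar U(x)=U(|x|+\nu)$. Since $U$ is stationary, $\bar y(s_1,0)\ge r/4$ for small $\nu>0$.

The function $\bar U$ is the minimum of two translates of $U$, so it is a supersolution. Thus $\bar y$ decreases to a stationary solution between $0$ and $\bar U$. That solution decays at infinity and stays below $\theta$, so it vanishes. The convergence is uniform. Since $f'(0)<0$, it also holds in $H^2$. The energy identity gives $\int_0^\infty\|\bar y_t\|_2^2\,dt\le E$.

For large $s$, we concatenate three paths:
\begin{itemize}
\item the linear interpolation from $0$ to $\bar y(s)$ in unit time, whose cost tends to zero as $s\to\infty$;
\item the reversed path from $\bar y(s)$ to $\bar U$, whose control is $-2\bar y_t$ and whose cost is at most $E$;
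\item the path from $\bar U$ given by Lemma~\ref{lem:push}.
\end{itemize}
The resulting solution is nonnegative. Truncating the control far away in space changes the solution by at most $r/4$ in supremum norm. Finally, we wait at $0$ at the beginning, so that the support fits in the stated box.
\end{proof}

\section{Proof of Theorems~\ref{thm:back}, \ref{thm:front} and \ref{thm:nucl}}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:back}}

Choose $A_0$ so large that $\max_{Q\in\mathcal Q}\zeta_Q\le A_0$ except with probability $\frac12e^{-3E/\eps}$. On this event $|X^S|\le A_0$. The function $v=\phi^S-X^S$ solves
\[
\partial_tv=\Delta v-v+\big(\tilde f(\phi^S)+\phi^S\big).
\]
The last term is bounded, so $|v|\le A$ for a constant $A$. This gives $|\phi^S|\le C$.

Take $d_0,\beta',\sigma$ from Lemma~\ref{lem:tube}. Call a cell of $\mathcal Q$ \emph{bad} if $\zeta_Q>\beta'/2$. By independence, there is $k_0$ such that every square of side $10\ell$ meets at most $k_0$ bad cells, except with probability $\frac12e^{-3E/\eps}$. Let $\Omega_\beta$ be the intersection of the two events.

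By \eqref{e:X}, there is $d_1$ such that $|X^S|\le\beta'$ within distance $d_0$ of any point that is at distance at least $d_1$ from all bad cells. Call a point \emph{free} if its distance from all bad cells is at least $d_2$, where $d_2\gg d_1$ is a constant to be chosen.

From a free point $(t,x)$, consider the segments $s\mapsto(t-s,x+\omega s)$, $0\le s\le\ell$, with $|\omega|\le\sigma$. At most $k_0$ bad cells are relevant to them. For a given bad cell, the slopes for which the segment passes within $d_1$ of it have measure $O(d_1/d_2)$. The slopes for which the segment ends within $d_2$ of it have measure $O(d_2/\ell)$. So if $d_2$ is large and $\eps$ is small, some segment stays at distance $d_1$ from all bad cells and ends at a free point.

Repeating this, we obtain a $\sigma$-Lipschitz path back to time zero. Lemma~\ref{lem:tube} gives $|\phi^S|\le\beta$ at every free point, which proves Assertion 1.

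For Assertion 2, the difference $d=\phi^S-\phi^{S'}$ solves $\partial_td=\Delta d+Pd$ in the box, with $P$ bounded. By Assertion 1, $P\le-2\gamma$ except during a set of times of bounded measure. The Feynman--Kac formula gives
\[
|d(t,x)|\lesssim e^{-2\gamma\varrho}+e^{-\varrho/4},
\]
where the second term bounds the probability of leaving through the sides.

It remains to prove \eqref{e:LD}. Let $S'$ consist of the cells of $S$ within distance $2\varrho$ of $Q$, for a large fixed $\varrho$. On $\Omega_r$ we have $|\phi^S-\phi^{S'}|\le Ce^{-\gamma\varrho}$ on $Q$. Up to translation, there are finitely many possible pairs $(S',Q)$. For each of them, $X^{S'}$ satisfies the Gaussian large deviation principle \cite[Section~4.9]{Bog98}, with rate equal to the cost of the control. By \eqref{e:cont}, $\phi^{S'}$ is a continuous function of $X^{S'}$. The contraction principle and Lemma~\ref{lem:energy} bound the probability that $\phi^{S'}$ reaches a level $y'$ on $Q$ by $e^{-(E(y')-o(1))/\eps}$. We conclude by taking $\varrho$ large and $y'$ close to $y$. \qed

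\subsection{Proof of Theorem~\ref{thm:front}}

For integers $s\ge0$ and $z$, put $S=[s,s+\ell+M]\times[z-2C_0M,z+2C_0M]$. Let $\psi=\psi_{s,z}$ solve
\[
\partial_t\psi=\Delta\psi+F_{\phi^S}(\psi),\qquad \psi(s+\ell,\cdot)=\one_{(-\infty,z]},
\]
up to time $s+\ell+M$. Then $0\le\psi\le1$. With $t$ measured from $s+\ell$, exponential barriers give
\begin{equation}\label{e:tails}
\psi\le e^{C_0t-(x-z)},\qquad 1-\psi\le e^{C_0t+(x-z)} .
\end{equation}
At the final time, let $Z^+$ be the least integer $k$ such that $\psi\le\varsigma^3$ on $[z+k,\infty)$. Let $Z^-$ be the greatest integer $k$ such that $\psi\ge1-\varsigma^3$ on $(-\infty,z+k]$. By \eqref{e:tails}, $|Z^\pm|\le C_0M+\ell$. The law of $(Z^+,Z^-)$ does not depend on $(s,z)$. We define
\[
c_\eps=\frac{\EE Z^+}{M+\ell}.
\]

\begin{lem}\label{lem:calm}
If $r_1$ is small enough in terms of $f$ and $r$, then $\EE(Z^+-Z^-)\lesssim\ell$ and $c_\eps\to c$.
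\end{lem}

\begin{proof}
Except with probability $M^{-1}$, all cells of $S$ are quiet. The exceptional event contributes $O(1)$ to $\EE Z^\pm$. Outside it, $\phi^S$ is calm everywhere by \eqref{e:quiet}. So $\psi$ solves the deterministic equation up to a forcing of size $2Kr_1$.

Choose a radius $r'\ll r$, and then a time $s'$ after which (F1) has reduced a distance $r'$ from the waves to $r'/2$. If $r_1$ is small, the forcing changes the solution by less than $r'/2$ during the time $s'$. The same is true during the bounded initial period in which the step approaches a wave. By induction, after that period,
\[
\|\psi(t)-m(\cdot-z(t))\|_\infty\le r
\]
for a path $z(\cdot)$ whose Lipschitz constant depends only on $f$ and $r$.

To the right of $z(t)+C$ we have $\psi\le2r$, and so $F_{\phi^S}(\psi)\le-2\gamma\psi$. For small $\mu>0$, the function $Ce^{-\mu(x-z(t))}$ is a supersolution in that region. By \eqref{e:tails}, it dominates $\psi$ at the end of the initial period, and hence at all later times. The same argument applies to $1-\psi$ on the left. Therefore
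\[
Z^\pm=z(M)-z+O(\eps^{-2}),
\]
which proves the first claim.

For the second claim, fix a large $s''$ and divide time into steps of that length. Suppose that $|\phi^S|\le\beta$ within distance $\ell$ of the front during a step, where $\beta$ is small in terms of $s''$. By (F1) and \eqref{e:speed}, $z(\cdot)$ then advances by $cs''+O(1)$ in that step, with $O(1)$ independent of $s''$. On $\Omega_\beta$, Theorem~\ref{thm:back}(1) shows that this applies to all but a fraction $o(1)$ of the steps. Thus $\limsup|c_\eps-c|\lesssim1/s''$, and $s''$ is arbitrary.
\end{proof}

We now prove the theorem, working on $\Omega^\Lambda$. Let $S\subset\Lambda$. After time $s+\ell$ and within distance $2C_0M-\ell$ of $z$, we have $|\phi-\phi^S|\lesssim e^{-\gamma\ell}$. Further away, $\psi$ is within $\varsigma^3$ of an integer by \eqref{e:tails}. Since
\[
|F_\phi(\psi)-F_{\phi^S}(\psi)|\le2K\min\{|\phi-\phi^S|,\ \dist(\psi,\ZZ)\},
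\]
we obtain $\Res\psi\le\varsigma/2$ in $\Lambda$. Where $g(\phi)=0$, we also obtain $\Res\psi\ge-\varsigma/2$. The same holds for the mirror image of the construction.

Consider Assertion 1. Suppose that at an integer time $s$ we have $w^-\le n$ near an interval $[z,z']$, and $w^-\le n-1$ on it. Suppose that its ends are integers and that its length is at least $R$. We perform one \emph{round} of duration $\ell+M$, in two stages.

During the first $\ell$ units of time we use the crude rule. This moves both ends inwards by $(C_0+1)\ell$, to points $\tilde z$ and $\tilde z'$.

During the next $M$ units we apply Lemma~\ref{lem:margin}. At points $y$ with $y+C_0M+\ell\le\tilde z'$, we compare with $n-1+\psi_{s,\tilde z}$. The remaining points satisfy $y-C_0M-\ell\ge\tilde z$, and there we compare with the mirror image started at $\tilde z'$. Since $\varsigma^3<\varsigma^2$, at the end of the round we have $w^-\le n-1$ on a new interval. Each of its ends has moved inwards by $(C_0+1)\ell$ plus a copy of $Z^+$.

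The bound $w^-\le n$ is preserved by the crude rule, on a set that shrinks by at most $2C_0M$ on each side per round. There are at most $M^3$ rounds, so $I_x$ is wide enough.

The position of an end at the start of a round depends only on the earlier noise. Its displacement during the round is a function of the later noise, translated to that position. So the successive displacements of each end are independent and identically distributed. They are $O(M)$, and their mean is $c_\eps(M+\ell)+O(\ell)$. By Hoeffding's inequality and a union bound over the rounds, each end stays within $R/2$ of the line of speed $c_\eps$, except with probability $M^3e^{-M^2/C}$. A further union bound covers all integer starting points in $\Lambda$.

Under the hypotheses of Assertion 1, the interval therefore keeps length at least $R$, and at the end it contains $[x-R,x+R]$. Non-integer starting points, and the incomplete rounds at the beginning and at the end, are handled by the crude rule. They cost $O(M)\ll R$. This proves Assertion 1.

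Assertion 2 is proved in the same way, with an expanding interval on which $w^+\ge n$. In each round, each end moves outwards by a copy of $Z^-$ minus $(C_0+1)\ell$. By Lemma~\ref{lem:calm}, the mean displacement is again $c_\eps(M+\ell)+O(\ell)$. Only the inequality $\Res\psi\le\varsigma/2$ is used here, so no condition on $g(\phi)$ is needed. \qed

\subsection{Proof of Theorem~\ref{thm:nucl}}

We use Theorem~\ref{thm:back} with $\mathcal Q=B$. We also use the following form of the Cameron--Martin theorem \cite[Section~2.4]{Bog98}. If $\mathcal A$ is a symmetric set of noises and $G$ is a control, then
\begin{equation}\label{e:CM}
\PP\big(\sqrt{2\eps}\,\dot W-G\in\mathcal A\big)\ge e^{-\|G\|_2^2/(4\eps)}\ \PP\big(\sqrt{2\eps}\,\dot W\in\mathcal A\big).
\end{equation}

\medskip
\emph{Step 1: hot points.} On $\Omega_r$, comparison with $S'=\emptyset$ shows that $\phi^B$ is negligible at distance more than $2\ell$ from $B$. Summing \eqref{e:q} over the remaining cells gives $\PP(B\text{ is hot})\lesssim\qq L^2$. Only $O(RL)$ of these cells are not contained in the core. So, outside an event of probability $\lesssim\qq L^2M^{-1/2}$, up to the top of $B$ we have $\phi^B>-b_0$, and $\phi^B<\theta-2\eta$ outside the core. We assume this from now on. In particular $g(\phi^B)\ge0$, and so $w^B\ge0$.

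Let $Y$ be the stochastic convolution of the noise in $B$ after time $\tau$. By the strong Markov property and \eqref{e:X}, we have $|Y|\le r_2$ up to the top of $B$, except with conditional probability $M^{-1}$. We assume this too, at a cost $\lesssim\qq L^2M^{-1}$.

Let $S$ be the part of $B$ after time $\lceil\tau\rceil$. Then $|X^S|\le2r_2$, so $|\phi^S|\le r_1/2$ by \eqref{e:quiet}. By Theorem~\ref{thm:back}(2), $\phi^B$ is calm from time $\tau_1=\lceil\tau\rceil+\ell$ to the top of $B$. This proves (R1).

The function $w^B$ vanishes up to time $\tau$, and its source $g(\phi^B)$ is bounded and supported in the core. By Duhamel's formula, at horizontal distance $d$ from the core,
\begin{equation}\label{e:wB}
w^B(t,x)\lesssim e^{C_0(t-\tau)-d}\,(1+t-\tau).
\end{equation}
This proves (R2), provided that $C_3=(C_0+1)C_2+10$.

At time $\tau$ we have $u^B\le\theta$. By \eqref{e:v}, $u^B-Y\le1+r$ afterwards. Hence $0\le w^B\le1+2r$ after time $\tau_1$. By \eqref{e:calm},
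\begin{equation}\label{e:onelayer}
w^B(t,\cdot)\le1+2re^{-2\gamma(t-\tau_1)} .
\end{equation}
So a hot block creates at most one layer.

\medskip
\emph{Step 2: trials.} Take $s_1$ from Lemma~\ref{lem:push}, and consider the times $\tau_k=\tau_1+(k-1)s_1$. Call $\tau_k$ \emph{promising} if $\tau_{k+1}$ is below the top of $B$ and the following two conditions hold:
\begin{itemize}
\item $-r\le u^B(\tau_k,\cdot)\le2$;
\item the deterministic solution started from $u^B(\tau_k,\cdot)$ is at least $r/4$, after time $s_1$, at some point at distance at least $R$ from the sides of $B$.
\end{itemize}
This is decided by the noise up to time $\tau_k$. Call the trial \emph{successful} if $u^B(\tau_{k+1},\cdot)\ge1-r$ on an interval of length $2D$.

At a promising time, let $G$ be the control from Lemma~\ref{lem:push}. Let $\mathcal A$ be the event that all cells of $B$ in the time slab of the trial are quiet, and that those within distance $\ell$ of the control have $\zeta_Q\le\beta'$. For every fixed $\beta'>0$, this event is symmetric and has probability at least $\frac12$. If $\beta'$ is small, then \eqref{e:X} and \eqref{e:cont} show that the trial succeeds whenever the noise minus $G$ lies in $\mathcal A$.

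By \eqref{e:CM}, each promising trial therefore succeeds with conditional probability at least $\frac12e^{-\kappa/\eps}$. The probability of $e^{3\kappa/\eps}$ promising trials without any success is at most $\exp(-e^{\kappa/\eps})$. We discard this event.

\medskip
\emph{Step 3: survival produces promising times.} Suppose that $w^B(\tau_k,x_k)>r$, where $\tau_1+\ell\le\tau_k\le\tau+M$. In a calm background, $re^{-2\gamma t}$ is a supersolution. By \eqref{e:speed}, there is a point $x_{k-1}$ with $|x_{k-1}-x_k|\le C$ and $w^B(\tau_{k-1},x_{k-1})>r$. We continue in this way backwards for a time $\ell$. The resulting path stays in a bounded number of squares of side $\ell$.

Work on $\Omega_\beta$, with $\beta$ small in terms of $s_1$. By Theorem~\ref{thm:back}(1), there is a step $[\tau_{i-1},\tau_i]$ of the path during which $|\phi^B|\le\beta$ within distance $\ell$ of $x_i$. In that region, $w^B$ solves the deterministic equation up to a forcing $2K\beta$, and it differs from $u^B$ by at most $\beta$. By \eqref{e:speed} and Gr\"onwall's lemma, the deterministic solution started from $u^B(\tau_{i-1},\cdot)$ is at least $r/2$ at the point $x_i$ after time $s_1$. By \eqref{e:wB}, $x_i$ is within $O(M)$ of the core. Thus $\tau_{i-1}$ is promising.

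Since $M/\ell\gg e^{3\kappa/\eps}$, one of two things happens by time $\tau+M$.

In the first case, $\sup_xw^B\le r$ at some trial time. Then $w^B$ decays exponentially from that time on. Hence $w^B(\tau',\cdot)\le\varsigma^3$, and $\nN_B$ fails.

In the second case, some trial succeeds. Then $w^B\ge1-2r$ on an interval of length $2D$, which is within $O(M)$ of the core by \eqref{e:wB}. By \eqref{e:calm} and (F2), this interval expands at speed $c'$ up to the top of $B$. Since $1-3r>\theta$, the event $\nN_B$ occurs. Take $C_2=1+7/c'$. At time $\tau'-\ell$, the interval has length at least $12R$. Comparing with the subsolution $1-2re^{-2\gamma t}$ and using \eqref{e:speed}, we get $w^B(\tau',\cdot)\ge1-\varsigma^3$ on its central part of length $10R$.

Together with \eqref{e:onelayer}, this proves (R3). The second estimate of the theorem follows.

\medskip
\emph{Step 4: the lower bound on $J_\eps$.} Place in the core $\gtrsim L^2$ disjoint integer translates $\mathcal W_i$ of the box in Lemma~\ref{lem:path}. Let $G_i$ be the corresponding controls. Let $\mathcal A_i$ be the event that all cells of $B$ are quiet, and that those within distance $\ell$ of $\mathcal W_i$ have $\zeta_Q\le\beta'$. Let $\mathcal E_i$ be the event that the noise minus $G_i$ lies in $\mathcal A_i$. By \eqref{e:CM},
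\[
\PP(\mathcal E_i)\ge\tfrac12e^{-(E+\kappa/2)/\eps}.
\]

We claim that $\mathcal E_i\subset\nN_B$ if $\beta'$ is small. Before $\mathcal W_i$ begins, $|u^B|\le r_1$ by \eqref{e:quiet}. So $v=u^B-X^B$ satisfies
\[
\partial_t|v|\le\Delta|v|-2\gamma|v|+C|X^B| .
\]
By \eqref{e:X}, this gives $|u^B|\lesssim\beta'$ within distance $\ell/4$ of $\m\mathcal W_i$ when $\mathcal W_i$ begins.

Now apply \eqref{e:cont} over the duration of $\mathcal W_i$. Within distance $\ell/8$ of $\mathcal W_i$ we compare $u^B$ with the controlled path, and elsewhere we compare it with $u^{B\setminus\mathcal W_i}$. When $\mathcal W_i$ ends, we find that $u^B\ge-r$ everywhere and that $u^B\ge1-r$ on an interval of length $2D$. All later cells are quiet. So \eqref{e:v} and (F2) give $\sup_xu^B\ge1-3r>\theta$ at the top of $B$, which is the claim.

On $\mathcal E_i$, all cells outside $\mathcal W_i$ are quiet. By \eqref{e:quiet} and the claim, some cell of $\mathcal W_i$ is not. Hence the events $\mathcal E_i$ are disjoint, and
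\[
J_\eps L^2=\PP(\nN_B)\gtrsim L^2e^{-(E+\kappa/2)/\eps}.
\]
This completes the proof of Theorem~\ref{thm:nucl}, and with it that of Theorem~\ref{thm:main}. \qed

\end{document}
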